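# The Donaldson–Uhlenbeck compactification over a Kähler surface is a complex space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every compact Kähler surface, and in every rank, the complex structure of the moduli space of stable bundles extends to the Donaldson–Uhlenbeck compactification. This is the surface case of a conjecture of Buchdahl, Teleman and Toma, previously known for integrally polarised projective surfaces. We give local models in terms of ADHM spaces. On non-Kähler surfaces we prove the same result away from reducible connections.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler surface. Stability means slope stability with respect to $\omega$. Fix $r\ge1$, $c_1\in H^2(X,\mathbb Z)$ and $c_2\in\mathbb Z$, and let $\mu$ be the corresponding slope.

Let $\mathcal M$ be the set of pairs $(F,Z)$, where $F$ is a polystable holomorphic bundle of rank $r$, taken up to isomorphism, $Z$ is an effective $0$-cycle, and
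$$c_1(F)=c_1,\qquad c_2(F)+\deg Z=c_2 .$$
By the Donaldson–Uhlenbeck–Yau theorem, $\mathcal M$ is the space of ideal Hermitian–Yang–Mills (HYM) connections. It is compact in the Uhlenbeck topology. It contains the moduli spaces $M^{s}\subset M^{ps}=\{Z=0\}$ of stable and polystable bundles.

A subscript $\mathcal D$ will mean that $\det F$ is a fixed holomorphic line bundle $\mathcal D$. Depending on the author, the *Donaldson–Uhlenbeck compactification* is $\mathcal M_{\mathcal D}$, or the closure in it of $M^{ps}_{\mathcal D}$ or of $M^s_{\mathcal D}$.

**Conjecture** ([BTT2, Conjecture 1, $n=2$]; see also [Z, §§1, 6]). *The complex structure of $M^s_{\mathcal D}$ extends to the Donaldson–Uhlenbeck compactification.*

### Previous results

- For $X$ projective and $[\omega]$ integral, Li [Li] made the compactification a projective variety in rank two. Greb, Sibley, Toma and Wentworth [GSTW] treated polarised projective manifolds in all ranks and dimensions, extending the weak normalisation of $M^s_{\mathcal D}$. These proofs use Quot schemes and restriction to ample curves.
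- On Kähler manifolds, Buchdahl and Schumacher [BS2] constructed a complex moduli space of polystable bundles, without ideal points.
- Buchdahl, Teleman and Toma proved that rank two semistable families map continuously to the compactification [BTT1]. They extended the complex structure across the ideal points for $SU(2)$ and $c_2=1$ on class VII surfaces [BTT2].
- Zhou [Z] recently realised Uhlenbeck limits on Kähler surfaces inside flat families. He deduced boundedness of semistable sheaves and continuity for smoothable families, and he records the conjecture as open.

### Results

A *family* over a complex space $S$, possibly non-reduced, is an $S$-flat coherent sheaf on $S\times X$ with torsion-free fibres. Unless stated otherwise, the fibres have invariants $(r,c_1,c_2)$.

For a torsion-free sheaf $E$, let $Z(E)$ be the cycle of $E^{\vee\vee}/E$. If $E$ is semistable, choose a Jordan–Hölder filtration with torsion-free quotients and put
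$$\gamma(E)=\big((\operatorname{gr}E)^{\vee\vee},\,Z(\operatorname{gr}E)\big)\in\mathcal M .$$
This is independent of the filtration [BTT1, Appendix]. It is obtained from $\gamma(E^{\vee\vee})$ by adding $Z(E)$ to the cycle.

We give $\mathcal M$ the direct image structure sheaf $\mathcal O_{\mathcal M}=\gamma_*\mathcal O$. Explicitly, a section over an open set $U$ assigns a function $f_E\in\mathcal O(S)$ to every semistable family $E$ over any $S$ with all $\gamma(E_s)\in U$. The assignment must be compatible with isomorphisms and base change.

**Theorem A.** *$(\mathcal M,\mathcal O_{\mathcal M})$ is a compact complex space. Moreover:*

1. *In every family the semistable locus is open, and $\gamma$ is holomorphic on it.*
2. *$M^s$ and $M^{ps}$ are Zariski open in $\mathcal M$. The induced structure on $M^s$ is the usual one, including nilpotents.*
3. *The map $\det:\mathcal M\to\operatorname{Pic}X$ is holomorphic. The conjecture holds for each of the three versions of the compactification.*

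Let $M(r,n)\to M_0(r,n)$ be the map from the Gieseker to the Uhlenbeck moduli space of framed sheaves on $\mathbb P^2$ (see §3).

**Theorem B.** *Let $(F,Z)\in\mathcal M$, $Z=\sum n_x x$ and $G=\operatorname{Aut}F$. There is a $G$-invariant closed complex subspace $T$ of an invariant neighbourhood of $0$ in*
$$H^1(X,\mathcal End\,F)\times\prod_x M_0(r,n_x)$$
*such that $\mathcal M$ near $(F,Z)$ is homeomorphic to $T/\!/G$ near $0$. The structure sheaf is the invariant direct image of $\mathcal O_{\widetilde T}$, where $\widetilde T$ is the base change of $T$ to $\prod_x M(r,n_x)$.*

**Theorem C.** *Let $X$ be any compact complex surface with a Gauduchon metric. The set of $(F,Z)\in\mathcal M_{\mathcal D}$ with $F$ stable is open, and the complex structure of $M^s_{\mathcal D}$ extends to it.*

On non-Kähler surfaces the extension can fail at reducible connections [BTT2, §1.2]. We do not treat the part of [BTT2, Conjecture 1] that concerns dimension at least three.

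### Method

The strategy is taken from Höring and Peternell [HP]. They start with a contraction that exists topologically and give its target the direct image sheaf. They then show that this is a complex space, using the fact that the defect lies over finitely many points and is therefore finite-dimensional.

Our contraction is $\gamma$, and our finite set is the set of bubbling points. In place of their infinitesimal neighbourhoods we use a normal form for transition functions outside small bidiscs around these points. Its polar part is a finite-dimensional ADHM datum. We do not use the contraction theorem of [HP] itself.

The description of instantons by framed bundles and rational transition functions goes back to Donaldson [D] and Atiyah [A]. Lemma 3(b) and the use of local GIT quotients follow ideas of Buchdahl and Schumacher [BS1, BS2] from the case without bubbling.

## 2. Standard facts

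**(F1) Uhlenbeck topology** [DK, §4.4]. The space $\mathcal M$ is compact and metrisable. Suppose $(F_\nu,Z_\nu)\to(F,Z)$, and let $A_\nu,A$ be the HYM connections. Then there are smooth isomorphisms $\phi_\nu:F\to F_\nu$ over $X\setminus\operatorname{supp}Z$ with $\phi_\nu^*A_\nu\to A$ in $C^\infty_{loc}$. Moreover $c_2(A_\nu)+Z_\nu\to c_2(A)+Z$ as measures. Here the Chern form $c_2(A)$ differs from the normalised energy density by a fixed smooth form.

**(F2) Bogomolov–Lübke inequality** [LT]. A stable torsion-free sheaf $Q$ satisfies $\operatorname{ch}_2(Q)\le c_1(Q)^2/(2\operatorname{rk}Q)$.

**(F3) Invariant theory** [S]. Let $G$ be reductive with maximal compact subgroup $G_c$. Let $V$ be a finite-dimensional $G$-module with a $G_c$-invariant Hermitian norm, and let $\kappa:V\to V/\!/G$ be the quotient.

Each fibre of $\kappa$ contains a unique closed orbit, and the norm attains its minimum over the fibre on that orbit. Every point of the fibre tends to the closed orbit under some one-parameter subgroup. The map $\kappa$ sends closed invariant sets to closed sets in the classical topology.

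It follows that for an open ball $\mathbb B$ about $0$, the set $\Omega=G\cdot\mathbb B$ is a union of fibres. The sets $\kappa(\mathbb B)$ form a basis of open neighbourhoods of $\kappa(0)$.

Finally, if $\mathcal A$ is a coherent analytic $G$-sheaf on $\Omega$, then $(\kappa_*\mathcal A)^G$ is coherent on $\kappa(\Omega)$ [R, HH]. In particular, $\kappa$ sends invariant analytic subsets of $\Omega$ to analytic subsets.

Holomorphic maps from a non-reduced space $S$ to a Hilbert space are understood as in [Dou]. Locally they are restrictions of maps on an ambient polydisc. Identities between them can be checked on infinitesimal neighbourhoods of points.

## 3. Framed sheaves

Write $\mathbb P^2=\mathbb C^2_{z,w}\cup\ell_\infty$. Let $M(r,n)$ be the moduli space of rank $r$ torsion-free sheaves on $\mathbb P^2$ with $c_2=n$ and a trivialisation on $\ell_\infty$, called the framing. We recall its description from [N, Chapters 2–3] and [NY].

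The space $M(r,n)$ is a smooth fine moduli space. Its points $m$ are the stable quadruples $(B_1,B_2,I,J)$ with $[B_1,B_2]+IJ=0$, modulo $GL_n$. The sheaf $E_m$ is the cohomology of the homogenisation of the monad
$$\mathcal O^n\xrightarrow{(B_1-z,\;B_2-w,\;J)^t}\mathcal O^n\oplus\mathcal O^n\oplus\mathcal O^r\xrightarrow{(w-B_2,\;B_1-z,\;I)}\mathcal O^n .$$
The Beilinson construction of this monad commutes with base change, so $M(r,n)$ also classifies families over complex spaces.

There is a projective surjection $\pi:M(r,n)\to M_0(r,n)$ onto the reduced affine quotient. It is equivariant for the action of $GL_r$ on framings. The points of $M_0(r,n)$ are pairs consisting of a framed bundle and a cycle in $\mathbb C^2$, and
$$\pi(m)=(E_m^{\vee\vee},Z(E_m)).$$
A fibre of $\pi$ consists of all finite-colength subsheaves of a given bundle with a given cycle. It is connected by [EL]. The zero quadruple gives the point $0=(\mathcal O^r,n[0])$.

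Put $p(z)=\det(z-B_1)$ and $q(w)=\det(w-B_2)$. The formulas
$$\sigma_1(v_1,v_2,\xi)=\xi+J(z-B_1)^{-1}v_1,\qquad \sigma_2(v_1,v_2,\xi)=\xi+J(w-B_2)^{-1}v_2$$
trivialise $E_m$ over $\{p\ne0\}$ and $\{q\neq0\}$ respectively. The transition function is
$$g_m=\sigma_1\sigma_2^{-1}=1-J(z-B_1)^{-1}(w-B_2)^{-1}I=1+\frac{R(z,w)}{p(z)q(w)},\tag{1}$$
where $R$ is a matrix polynomial of degree less than $n$ in each variable. The coefficients of $p,q,R$ are regular functions on $M_0(r,n)$.

Let $\ell$ be the projective line $z=z_0$. Restricting the monad shows that $H^*(E_m|_\ell(-1))$ is the cohomology of $B_1-z_0:\mathbb C^n\to\mathbb C^n$. Hence $E_m|_\ell$ is trivial exactly when $p(z_0)\ne0$. The analogous statement holds for $q$.

Let $\Delta$ be the unit bidisc. For $0<\epsilon<1$ put $\Delta_1=\Delta\cap\{|z|>\epsilon\}$ and $\Delta_2=\Delta\cap\{|w|>\epsilon\}$. Call a holomorphic function on $\Delta_1\cap\Delta_2$ *polar* if its Laurent series contains only terms $z^{-i}w^{-j}$ with $i,j\geq1$.

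Suppose a torsion-free sheaf $E$ on a bidisc has a continuous trivialisation near the boundary. Its *charge* is the relative second Chern number of $E^{\vee\vee}$ plus $\deg Z(E)$. This depends only on the homotopy class of the trivialisation.

**Lemma 1.**

(a) *A sequence in $M_0(r,n)$ tends to $0$ if and only if $(p,q,R)\to(z^n,w^n,0)$.*

(b) *Let $E$ be a flat family over $S$ of torsion-free sheaves on $\Delta$. Let $\tau_k$ be trivialisations on $S\times\Delta_k$ such that $g=\tau_1\tau_2^{-1}$ has $g-1$ polar. Then there is a unique holomorphic map $m:S\to\bigsqcup_nM(r,n)$ such that all roots of $p$ and $q$ have modulus at most $\epsilon$ and*
$$(E,\tau_1,\tau_2)\cong(E_m|_\Delta,\sigma_1,\sigma_2).$$

(c) *If $S$ is a point and $\sup|g-1|<1$, then $n$ is the charge of $E$ for the trivialisation $\chi_1\tau_1+\chi_2\tau_2$, where $(\chi_k)$ is a partition of unity.*

*Proof.* (a) Scaling the quadruples gives the coordinate ring of $M_0(r,n)$ a positive grading. The coefficients of $p-z^n$, $q-w^n$ and $R$ are homogeneous of positive degree. If they all vanish, then $E_m$ is trivial off the origin. By Hartogs' theorem $E_m^{\vee\vee}$ is then trivial, so $\pi(m)=0$. These functions therefore define a finite map whose fibre over the origin is $\{0\}$, which gives (a).

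(b) Let $W_k=\{|Z_k|>\epsilon|Z_0|\}\subset\mathbb P^2$, where $z=Z_1/Z_0$ and $w=Z_2/Z_0$. The series $g$ converges on $S\times(W_1\cap W_2)$ and equals $1$ on $\ell_\infty$. Glue trivial bundles on $S\times W_1$ and $S\times W_2$ to each other by $g$, and to $E$ by the $\tau_k$. This gives a family of framed sheaves. Let $m$ be its classifying map.

Pull this family back to $S\times\{|z|>\epsilon\}\times\mathbb P^1_w$. Since $g=1$ at $w=\infty$, the map $\tau_1$ extends to a trivialisation that equals the framing at $w=\infty$. So $p$ has no root in $|z|>\epsilon$. By its formula, $\sigma_1$ extends in the same way. Thus $\tau_1\sigma_1^{-1}$ is constant along $\mathbb P^1$ and equals $1$. The same argument applies to $\tau_2$.

Applied to $(E_m|_\Delta,\sigma_1,\sigma_2)$, the gluing returns the framed family $E_m$. This proves uniqueness.

(c) By the maximum principle, $|g-1|<1$ on $W_1\cap W_2$. So convex combinations of $\tau_1$ and $\tau_2$ trivialise $E_m$ over all of $W_1\cup W_2$. The charge is therefore $c_2(E_m)=n$. ∎

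## 4. A normal form away from finitely many points

Let $\Sigma\subset X$ be finite. For each $x\in\Sigma$ choose coordinates $(z,w)$ centred at $x$ and defined near the closure of the unit bidisc $U_x$. Choose them so that the $\overline U_x$ are disjoint.

Complete the $U_x$ to a finite cover $\mathcal U$ of $X$ by bidiscs $U_j$, each relatively compact in a chart. Take the $U_j$ so small that each $U_j\cap U_x$ lies in $\{|z|>1/2\}$ or in $\{|w|>1/2\}$. Fix $k(x,j)=1$ or $2$ accordingly.

For $0<\epsilon<1/2$, replace each $U_x$ by the two sets
$$U_{x1}=U_x\cap\{|z|>\epsilon\},\qquad U_{x2}=U_x\cap\{|w|>\epsilon\}.$$
This gives a cover $\mathcal U^\epsilon$ of $X_\epsilon=X\setminus\bigcup_x\{|z|,|w|\le\epsilon\}$.

Let $W$ be a holomorphic bundle on $X$. For an open set $U$, let $\mathcal H(U,W)$ be the space of holomorphic sections over $U$ that are restrictions of Sobolev $L^2_3$ sections over $X$, with the quotient norm. This is a Hilbert space, its norm dominates the supremum norm, and multiplication is bounded. On products of discs and annuli the norm is equivalent to the intrinsic $L^2_3$ norm.

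We form Čech cochains from these spaces, indexed by all ordered tuples, with
$$(\delta u)_{ij}=u_i-u_j,\qquad(\delta a)_{ijk}=a_{ij}+a_{jk}-a_{ik}.$$
Write $C^k=C^k(\mathcal U^\epsilon,W)$, and write $a_x=a_{x1,x2}$ for $a\in C^1$. Fix a trivialisation of $W$ near each $\overline U_x$.

**Lemma 2.** *There are bounded operators $P:C^1\to C^0$, one for each $\epsilon$, with the following properties.*

(a) *$h=1-P\delta$ is a projection onto $H^0(X,W)$, and $hP=0$.*

(b) *If $Pa=0$, then every $a_x$ is polar. The condition $Pa=0$ is preserved by restriction to a larger $\epsilon$.*

(c) *On $\ker P$, the operator $\Lambda a=(\delta a,(a_x)_{x\in\Sigma})$ has closed range, and its kernel is naturally $H^1(X,W)$.*

*Proof. Step 1: the cover $\mathcal U$.* Let $\beta$ be the Bergman projection of the disc and $K$ the canonical solution operator for $\partial/\partial\bar z$. Both are bounded on $L^2_k$ for every $k\ge0$. On a bidisc,
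$$f-\beta_z\beta_wf=K_z f_{\bar z}+\beta_zK_wf_{\bar w}.$$
So, in the $L^2_3$ norm, $f$ lies within $C\|\bar\partial f\|_{L^2_3}$ of a holomorphic function.

Let $(\chi_i)$ be a partition of unity for $\mathcal U$. For $a\in C^1(\mathcal U)$ put $f_i=\sum_k\chi_ka_{ik}$ and $\theta=\sum_j\chi_j\bar\partial f_j$. Since $a$ is holomorphic, $\theta$ lies in $L^2_3$ and depends continuously on $a$. We have
$$f_i-f_j=a_{ij}-\sum_k\chi_k(\delta a)_{ijk},$$
and, on $U_i$,
$$\theta-\bar\partial f_i=\sum_{j,k}\chi_j\,\bar\partial\chi_k\,(\delta a)_{ijk},\qquad \bar\partial\theta=\sum_{j,k}\bar\partial\chi_j\wedge\bar\partial\chi_k\,(\delta a)_{ijk}.$$

Let $C'\subset C^1(\mathcal U)$ be the subspace on which the harmonic part of $\theta$ vanishes. It is closed, has finite codimension, and contains the coboundaries.

For $a\in C'$, Hodge theory gives a global section $v$ with $\|\theta-\bar\partial v\|_{L^2_3}\le C\|\delta a\|$. Applying the bidisc estimate to each $f_i-v$ gives $u\in C^0(\mathcal U)$ with
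$$\|a-\delta u\|\le C\|\delta a\|.\tag{2}$$
Hence $\delta C^0(\mathcal U)=C'\cap\ker\delta$, which is closed. Also, cocycles modulo coboundaries inject into $H^1(X,W)$. They surject, because $\bar\partial$ can be solved on slightly larger bidiscs.

Let $P_0$ be orthogonal projection onto $\delta C^0(\mathcal U)$, followed by the inverse of $\delta$ on $H^0(X,W)^\perp$. Then $1-P_0\delta$ projects onto $H^0(X,W)$ and kills the image of $P_0$. Since $\ker P_0$ is orthogonal to the coboundaries, (2) gives
$$\|a\|\le C\|\delta a\|\qquad\text{for }a\in C'\cap\ker P_0.\tag{3}$$

*Step 2: the cover $\mathcal U^\epsilon$.* For $a\in C^1$, decompose
$$a_x=a_x^{++}+a_x^{-+}+a_x^{+-}+a_x^{--}$$
according to whether the exponents of $z$ and $w$ are non-negative or negative. These projections are bounded. Indeed, in one variable the Cauchy formula bounds the non-negative part away from the outer circle and the negative part away from the inner circle, and subtraction gives the remaining bounds. Apply this in each variable.

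Define $L:C^1\to C^0$ by
$$(La)_{x1}=a_x^{++}+a_x^{-+},\qquad(La)_{x2}=-a_x^{+-},\qquad (La)_j=0 .$$
Then $(\delta La)_x=a_x-a_x^{--}$ and $L\delta L=L$. For $u\in C^0$ we have $(\delta u)_x^{--}=0$. So the components of $u-L\delta u$ on $U_{x1}$ and $U_{x2}$ agree, and they extend to $U_x$. Thus $1-L\delta$ is a bounded projection of $C^0$ onto $C^0(\mathcal U)$.

Define $\rho:C^1\to C^1(\mathcal U)$ by
$$(\rho a)_{jj'}=a_{jj'},\quad(\rho a)_{xx}=0,\quad(\rho a)_{xj}=a_{xk,j},\quad(\rho a)_{jx}=a_{j,xk},$$
where $k=k(x,j)$. Then $\rho\delta=\delta$ on $C^0(\mathcal U)$. Set
$$P=L+P_0\rho(1-\delta L).$$
We get $1-P\delta=(1-P_0\delta)(1-L\delta)$, which gives (a). Since $L\delta P=L$, the condition $Pa=0$ is equivalent to $La=0$ and $P_0\rho a=0$. This gives (b).

For (c), note that $a_{ii}$ and $a_{ij}+a_{ji}$ are controlled by $\delta a$. Exchanging the indices $x1$ and $x2$ in a component of $a$ changes it by terms controlled by $\delta a$ and $a_x$. Therefore
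$$\|a\|\le C(\|\rho a\|+\|\Lambda a\|),\qquad\|\delta\rho a\|\le C\|\Lambda a\|.$$
By (3), $\Lambda$ is bounded below on the closed finite-codimensional subspace $\ker P\cap\rho^{-1}C'$ of $\ker P$. So it has closed range. Finally, $\rho$ identifies its kernel with the cocycles in $\ker P_0$, that is, with $H^1(X,W)$. ∎

We make these choices compatibly. Fix one stable bundle in each isomorphism class, with trivialisations near the $\overline U_x$. Choose $P$ for $\mathcal Hom(F_1,F_2)$ for each pair of these bundles. Write polystable bundles as direct sums of them, use the direct sum trivialisations, and apply $P$ to each matrix entry.

Let $F,F'$ be polystable with $\mu(F)\ge\mu(F')$. Every $u_0\in\operatorname{Hom}(F,F')$ is then a matrix of scalars, and it is zero if the inequality is strict. Hence
$$P(a'u_0)=P(a')u_0,\qquad P(u_0a)=u_0P(a)\tag{4}$$
for cochains $a$ in $\mathcal End\,F$ and $a'$ in $\mathcal End\,F'$.

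### Presentations

Let $E$ be a family over $S$, with any invariants, that is locally free near $S\times\overline{X_\epsilon}$. Locally on $S$, it is trivial near $S\times\overline U_i$ for each $U_i\in\mathcal U^\epsilon$. Indeed, the double dual of a fibre is trivial on a slightly larger bidisc, and frames on a Stein neighbourhood of $\overline U_i$ extend by Cartan's Theorem B.

Let $F$ be polystable. An *$F$-presentation* of $E$ is a collection of isomorphisms $\tau_i:E\to F$ over $S\times U_i$ such that, in these trivialisations, the $\tau_i^{\pm1}$ are holomorphic maps from $S$ to the spaces $\mathcal H(U_i,\cdot)$.

Write $\tau_i\tau_j^{-1}=1+a_{ij}$. The presentation is *normal* if $Pa=0$. In that case Lemmas 2(b) and 1(b) attach to it maps $m_x:S\to\bigsqcup_n M(\operatorname{rk}F,n)$ for $x\in\Sigma$.

An invertible $u\in C^0$ replaces $\tau$ by $u\tau$. It replaces $a$ by $(u\cdot a)_{ij}=u_i(1+a_{ij})u_j^{-1}-1$.

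**Lemma 3.** *Let $F,F'$ be polystable with $\mu(F)\ge\mu(F')$. There is $\eta>0$ with the following properties.*

(a) *There is a holomorphic map $a\mapsto u(a)$ from $\{\|a\|<\eta\}$ to the invertible $0$-cochains of $\mathcal End\,F$ such that $P(u(a)\cdot a)=0$. If $Pa=0$, then $u(a)=1$.*

(b) *Let $\tau$ be a normal $F$-presentation of $E$, and $\tau'$ a normal $F'$-presentation of $E'$, with $\|a\|,\|a'\|<\eta$. For every homomorphism $f:E\to E'$ there is a holomorphic map $u_0:S\to\operatorname{Hom}(F,F')$ with $\tau_i'f=u_0\tau_i$ for all $i$.*

*Proof.* (a) The map $(v,a)\mapsto P((1+v)\cdot a)$ sends a neighbourhood of $0$ in $\ker h\times C^1$ to $\ker h$. Its derivative in $v$ at the origin is $P\delta$, the identity of $\ker h$. Apply the implicit function theorem.

(b) The cochain $u_i=\tau'_if\tau_i^{-1}$ satisfies $(\delta u)_{ij}=a'_{ij}u_j-u_ia_{ij}$. Put $u_0=hu$ and $v=u-u_0=P\delta u$. By (4) and normality,
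$$v=P(a'u-ua)=P(a'v-va).$$
For small $\eta$, the operator $v\mapsto v-P(a'v-va)$ is invertible, with inverse holomorphic in $(a,a')$. Hence $v=0$, also when $S$ is non-reduced. ∎

## 5. Weak convergence

Let $E_\nu$ be torsion-free sheaves, $F$ a polystable bundle and $Z=\sum n_xx$ an effective cycle. We write $E_\nu\rightharpoonup(F,Z)$ if there are arbitrarily small disjoint closed coordinate bidiscs $D_x$, centred at the points of $Z$, with the following properties.

- For large $\nu$, the sheaf $E_\nu$ is locally free outside $\bigcup D_x$. On that set there are smooth isomorphisms $\phi_\nu:F\to E_\nu$ with $\phi_\nu^*\bar\partial_{E_\nu}\to\bar\partial_F$ in $C^\infty_{loc}$.
- For large $\nu$, the charge of $E_\nu$ around $D_x$ is $n_x$. It is computed using $\phi_\nu$ and any frame of $F$ on a neighbourhood of $D_x$.

We have the implication
$$(E_\nu^{\vee\vee},Z(E_\nu))\to(F,Z)\text{ in }\mathcal M\quad\Longrightarrow\quad E_\nu\rightharpoonup(F,Z).\tag{5}$$
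Indeed, by (F1) the points of $Z(E_\nu)$ accumulate only on $\operatorname{supp}Z$. By Chern–Weil theory, the charge is the mass of $c_2(A_\nu)+Z(E_\nu)-c_2(A)$ on $D_x$, up to $o(1)$. It is therefore an integer tending to $n_x$.

**Lemma 4.** *Suppose $E_\nu\rightharpoonup(F,Z)$ and $\Sigma\supset\operatorname{supp}Z$. Fix $\epsilon$. For large $\nu$, the $E_\nu$ have normal $F$-presentations on $\mathcal U^\epsilon$ such that*
$$a_\nu\to0,\qquad m_{\nu,x}\in M(\operatorname{rk}F,n_x),\qquad\pi(m_{\nu,x})\to0\qquad(x\in\Sigma).$$

*Proof.* Take the $D_x$ inside $\{|z|,|w|<\epsilon/2\}$. Each $\overline U_i$ has a neighbourhood $U_i'\Subset X_{\epsilon/2}$ that is a product of discs and annuli.

Transport a fixed metric on $F$ to $E_\nu$ by $\phi_\nu$. Then $\mathcal Hom(F,E_\nu)$ has uniformly bounded curvature on $U_i'$, and $\bar\partial\phi_\nu\to0$ smoothly there. Apply Hörmander's estimate with weight $C(|z|^2+|w|^2)$, followed by interior elliptic estimates. This gives holomorphic maps $\phi_{\nu,i}:F\to E_\nu$ on $U_i'$ with $\phi_\nu^{-1}\phi_{\nu,i}\to1$ in $C^\infty(\overline U_i)$.

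Their inverses form presentations with $a_\nu\to0$. Normalise them by Lemma 3(a). We still have $a_\nu\to0$, and $\tau_{\nu,i}\phi_\nu\to1$ uniformly. So the trivialisation in Lemma 1(c) is homotopic to $\phi_\nu^{-1}$, and $m_{\nu,x}\in M(\operatorname{rk}F,n_x)$.

We may carry this out for any $\epsilon'<\epsilon$ and then restrict to $\mathcal U^\epsilon$. Restriction preserves normality and $m_{\nu,x}$, and it does not increase norms. Let $\epsilon'=\epsilon'_\nu$ tend to $0$ sufficiently slowly. Then $a_\nu\to0$ and, by Lemma 1(b), the roots of $p$ and $q$ tend to $0$. By (1), $R=pq\,a_{\nu,x}\to0$. Lemma 1(a) finishes the proof. ∎

**Lemma 5.** *A sequence has at most one weak limit in $\mathcal M$.*

*Proof.* Let $(F,Z)$ and $(F',Z')$ be two limits. Apply Lemma 4 to both, with $\Sigma=\operatorname{supp}(Z+Z')$. For large $\nu$, Lemma 3(b) applied to the identity of $E_\nu$ gives $\tau'=u_0\tau$ with $u_0\in\operatorname{Hom}(F,F')$.

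This matrix of scalars is invertible, so $F\cong F'$. The framed sheaves $m_{\nu,x}$ and $m'_{\nu,x}$ differ by a constant change of framing. They therefore have the same $c_2$, so $Z=Z'$. ∎

## 6. The chart

Fix $(F,Z)\in\mathcal M$. Take $\Sigma=\operatorname{supp}Z$ and $\epsilon=1/4$. The group $G=\operatorname{Aut}F$ is a product of general linear groups. It acts on presentations by $\tau\mapsto u\tau$. This conjugates $a$, preserves normality by (4), and changes the framings of the $m_x$ by constant matrices.

Embed $M_0=\prod_xM_0(r,n_x)$ equivariantly as a closed subvariety of a finite-dimensional $G$-module $N$, sending $0$ to $0$. Include the coefficients of each $p-z^{n_x}$, $q-w^{n_x}$ and $R$ among the coordinates.

Formula (1) then defines functions $g_{b,x}$ for all $b$ in the invariant open subset of $N$ where the roots of $p$ and $q$ have modulus less than $\epsilon$. For such $b$, and for $a\in\ker P\subset C^1(\mathcal U^\epsilon,\mathcal End\,F)$, put
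$$\Psi(a,b)=\Big(\big((\delta a)_{ijk}+a_{ij}a_{jk}\big)_{ijk},\ \big(1+a_x-g_{b,x}\big)_x\Big).$$
This map is holomorphic and $G$-equivariant. It vanishes at $(0,0)$, where its derivative in $a$ is $\Lambda$. The equation $\Psi=0$ says that $1+a$ is a cocycle whose component at $x$ is $g_{b,x}$.

Use $G_c$-invariant inner products. Let $H=\ker\Lambda\cong H^1(X,\mathcal End\,F)$ and $V=H\oplus N$. Let $\Pi$ be the orthogonal projection onto the closed range of $\Lambda$.

By the implicit function theorem, the zero locus of $\Pi\Psi$ near the origin is a graph $a=a(y,b)$ over a ball $\mathbb B\subset V$. Here $y$ is the $H$-component of $a$. Take $\mathbb B$ so small that $\|a\|<\eta$ on it, with $\eta$ as in Lemma 3 for $F'=F$.

The map $a(y,b)$ is $G_c$-equivariant, so the homogeneous terms of its Taylor series are $G$-equivariant. The series therefore converges on every translate of $\mathbb B$. It extends $a$ to a $G$-equivariant map on $\Omega=G\cdot\mathbb B$.

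Define
$$T=\{(y,b)\in\Omega\cap(H\times M_0):\Psi(a(y,b),b)=0\},\qquad\widetilde T=T\times_{M_0}\prod_xM(r,n_x).$$
The ideal of $T$ is generated by all scalar components of $\Psi$. It is coherent by the Noetherian property of coherent analytic sheaves. The map $\pi:\widetilde T\to T$ is equivariant, proper and surjective, with connected fibres. We write $t=\pi(\tilde t)$.

The cocycle $1+a$ defines a bundle on $\widetilde T\times X_\epsilon$. Over $U_{x1}\cup U_{x2}$, the maps $\sigma_1,\sigma_2$ identify it with the universal sheaf $E_{m_x}$. Gluing in the sheaves $E_{m_x}|_{U_x}$ gives a family $\mathcal E$ over $\widetilde T$.

The tautological isomorphisms $\tau_i$ form a normal presentation of $\mathcal E$. To check regularity at a boundary point of $U_i$ that lies in some $U_j\in\mathcal U^\epsilon$, write $\tau_i=(1+a_{ij})\tau_j$. The remaining boundary points lie on $\partial X_\epsilon$, where $\tau_{xk}=\sigma_k$ extends holomorphically.

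The construction has three properties.

**(T1)** The sheaves $\mathcal E_{\tilde t}$ over a given $t$ have a common double dual $F_t$ and a common cycle $Z_t$. They run through all finite-colength subsheaves of $F_t$ with cycle $Z_t$. This follows from the description of the fibres of $\pi$ in §3.

We have $(F_0,Z_0)=(F,Z)$. So, after shrinking $\mathbb B$, all $\mathcal E_{\tilde t}$ have invariants $(r,c_1,c_2)$.

**(T2)** Suppose a family over $S$ has a normal presentation whose data $(a,(m_x))$ at $s$ are those of a point $\tilde t\in\widetilde T$. Then, near $s$, the presented family is the pull-back of $(\mathcal E,\tau)$ by a unique map to $\widetilde T$.

To see this, translate by $G$ so that $t\in\mathbb B$. The data satisfy $\Psi=0$, so they factor through the graph $\Pi\Psi=0$ and then through $\widetilde T$. By Lemma 1(b), the data and the presented family determine each other.

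**(T3)** If $t_\nu\to0$, then $\mathcal E_{\tilde t_\nu}\rightharpoonup(F,Z)$.

Indeed, fix $\epsilon'<\epsilon$. By (1), for large $\nu$ the $\tau_i$ extend to $\mathcal U^{\epsilon'}$, and their transition functions tend uniformly to $1$. Take $\phi_\nu=(\sum\chi_i\tau_i)^{-1}$ for a fixed partition of unity on $X_{\epsilon'}$. The charges are $n_x$ by Lemma 1(c).

**Proposition 6.**

(a) *If $E$ is a family with $E_s\cong\mathcal E_{\tilde t}$, then near $s$ it is the pull-back of $\mathcal E$ by a map sending $s$ to $\tilde t$.*

(b) *Two maps $S\to\widetilde T$ with isomorphic pull-backs of $\mathcal E$ differ, locally on $S$, by a holomorphic map $S\to G$.*

*Proof.* In both parts, translate by constant elements of $G$ so that the points concerned lie over $\mathbb B$.

For (a), flatness implies that $E$ is locally free near $\{s\}\times\overline{X_\epsilon}$. Extend the presentation of $E_s$ by making it constant in trivialisations of $E$ near the sets $\{s\}\times\overline U_i$. Normalise it by Lemma 3(a), which does not change it at $s$. Now apply (T2).

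For (b), Lemma 3(b) shows that the two presentations differ by a map $u_0:S\to G$. Apply the uniqueness in (T2). ∎

## 7. Stability in the chart

Let $F'\subset F$ be a nonzero direct summand preserved by all $a_{ij}(t)$. The $\tau_i^{-1}F'$ glue to a subbundle of $F_t|_{X_\epsilon}$. In a frame of $F_t$ on $U_x$, its affine Grassmann coordinates extend meromorphically to $U_x$ by Levi's theorem. So it extends to a saturated subsheaf $F'_t\subset F_t$.

After translating $t$ into $\mathbb B$, which we take small, $\sum\chi_i\tau_i$ is a smooth isomorphism $F'_t\to F'$ over $X_\epsilon$. Since $H^2(X)\to H^2(X_\epsilon)$ is injective, we obtain
$$\mu(F'_t)=\mu(F')=\mu.\tag{6}$$

**Proposition 7.** *After shrinking $\mathbb B$, the following holds for all $t\in T$. Every saturated stable subsheaf of $F_t$ of maximal slope has the form $F'_t$. In particular, $F_t$ and $\mathcal E_{\tilde t}$ are semistable.*

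*Proof.* The assertion is $G$-invariant, so it suffices to treat $t$ near $0$.

*Step 1: degrees of subsheaves are bounded above.* The maps $p\sigma_1$ and $q\sigma_2$ are holomorphic on all of $U_x$ and extend to the double dual. Using a partition of unity for $\mathcal U$ and a metric on $F$, define a Hermitian form on $F_t$ by
$$|e|^2=\sum_x\chi_x\big(|p\sigma_1e|^2+|q\sigma_2e|^2\big)+\sum_j\chi_j|\tau_je|^2 .$$

As $t\to0$, we have $p\sigma_1\sigma_2^{-1}\to z^{n_x}$ on $U_{x2}$ and $q\sigma_2\sigma_1^{-1}\to w^{n_x}$ on $U_{x1}$. This follows from (1) and the maximum principle. So, in the frames $\tau_i$, the form converges in $C^\infty_{loc}$ to a metric on $F|_{X_\epsilon}$. Its curvature is therefore uniformly bounded on $\overline{X_{1/3}}$.

On $\{|z|,|w|<1/2\}$ the form is the pull-back of a flat metric by a generically injective map $F_t\to\mathcal O^{2r}$.

Let $E'\subset F_t$ be any subsheaf. On these small bidiscs, a local frame of $\det E'$ has squared norm $\sum|f_k|^2$ with $f_k$ holomorphic. So the curvature current of $\det E'$ is non-positive there. Elsewhere it is at most $C\omega$, because curvature decreases in subsheaves. Hence $\deg E'$ is bounded above, uniformly for $t$ near $0$.

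*Step 2: Chern classes are bounded.* Let $E'\subset F_t$ be saturated, stable and of maximal slope. It is reflexive, hence locally free. It is the first term of a filtration of $F_t$ with stable torsion-free quotients $Q_k$ of non-increasing slopes. Their slopes are bounded above by Step 1 and their total degree is fixed. So all $\deg Q_k$ are bounded.

Write the Hermite–Einstein Chern form of $\det Q_k$ as $\lambda_k\omega+\alpha_k$, with $\alpha_k$ anti-self-dual. The constants $\lambda_k$ are bounded, and
$$c_1(Q_k)^2=\lambda_k^2\int_X\omega^2-\|\alpha_k\|_{L^2}^2 .$$
By (F2),
$$\tfrac12c_1^2-c_2\le\operatorname{ch}_2(F_t)=\sum_k\operatorname{ch}_2(Q_k)\le\sum_k\frac{c_1(Q_k)^2}{2\operatorname{rk}Q_k}.$$
So the $\|\alpha_k\|_{L^2}$ are bounded, and the $c_1(Q_k)$ lie in a finite set. Each $\operatorname{ch}_2(Q_k)$ is bounded above and their sum is bounded below, so each is bounded. Thus $E'=Q_1$ has only finitely many possible Chern classes.

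*Step 3: passage to the limit.* Suppose $t_\nu\to0$ and $E'_\nu\subset F_{t_\nu}$ are counterexamples. By Step 2, (F1) and (5), a subsequence satisfies $E_\nu'\rightharpoonup(F'',Z'')$, with $F''$ polystable and $\mu(F'')\ge\mu$.

We claim that $\operatorname{supp}Z''\subset\Sigma$. Apply Lemma 4 with the finite set $\Sigma\cup\operatorname{supp}Z''$ to $E'_\nu$ and, using (T3), to $\mathcal E_{\tilde t_\nu}$. A presentation of $\mathcal E_{\tilde t_\nu}$ is also one of $F_{t_\nu}$. By Lemma 3(b), for large $\nu$ the inclusion $E'_\nu\to F_{t_\nu}$ is given by an injective $u_0:F''\to F$.

Let $x\in\operatorname{supp}Z''\setminus\Sigma$. The charge of $\mathcal E_{\tilde t_\nu}$ at $x$ is zero, so its transition function there is $g=1$. The transition function $g''$ of $E'_\nu$ satisfies $u_0g''=gu_0$, so $g''=1$. Since $E'_\nu$ is locally free, its framed sheaf at $x$ is trivial by Hartogs' theorem. Its charge is then zero, contradicting $x\in\operatorname{supp}Z''$. This proves the claim.

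We can now apply Lemma 4 to $E'_\nu$ on the original cover. Apply Lemma 3(b) to the resulting presentation and the tautological presentation of $F_{t_\nu}$. For large $\nu$ we get $u_0\in\operatorname{Hom}(F'',F)$ with $\tau_i(E'_\nu)=u_0(F'')$ for all $i$. Since $u_0(F'')$ is a direct summand of $F$, the subsheaf $E'_\nu$ is not a counterexample.

Semistability now follows from (6). ∎

**Lemma 8.** *Let $\lambda:\mathbb C^*\to G$ be a one-parameter subgroup, and let $F^{\ge k}$ be the sum of its weight spaces of weight at least $k$. Suppose $a(t)$ preserves all $F^{\ge k}$. Put $E=\mathcal E_{\tilde t}$ and $E^{k}=E\cap F^{\ge k}_t$. Then $\tilde t'=\lim_{s\to0}\lambda(s)\tilde t$ exists in $\widetilde T$, and*
$$\mathcal E_{\tilde t'}\cong\bigoplus_kE^k/E^{k+1},\qquad\gamma(\mathcal E_{\tilde t'})=\gamma(E).$$

*Proof.* The Rees sheaf $\sum_ks^{-k}E^k[s]$ defines a family over $\mathbb C$. Its fibre is $E$ for $s\neq0$ and $\bigoplus E^k/E^{k+1}$ for $s=0$. The maps $\lambda(s)\tau_i$ identify it with $F$ over $\mathbb C\times U_i$, with cocycle $1+\lambda(s)a\lambda(s)^{-1}$.

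By Lemma 1(b), each $\lambda(s)m_x$ extends holomorphically to $s=0$. So $\lambda(s)t$ has a limit in $V$. The limit lies in $\Omega$, because $\Omega$ is a union of fibres of $\kappa$. It lies in $T$, because $T$ is closed in $\Omega$.

Thus $\tilde t'$ exists, and $\mathcal E_{\tilde t'}$ is glued from the same data as the central Rees fibre. By (6), the filtration $E^k$ refines to a Jordan–Hölder filtration. So $\gamma$ is unchanged. ∎

Put $Y=\kappa(T)\subset V/\!/G$.

**Proposition 9.** *If the orbit $Gt$ is closed, then $F_t$ is polystable. The map $\tilde t\mapsto\gamma(\mathcal E_{\tilde t})$ factors through an injection $\bar\gamma:Y\to\mathcal M$.*

*Proof.* For a semistable sheaf of slope $\mu$, call the sum of its stable subsheaves of slope $\mu$ its socle. A sum of direct summands of $F$ is a direct summand. So, by Proposition 7, the saturation of the socle of $F_t$ has the form $F'_t$.

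Let $\lambda$ have weight $1$ on $F'$ and weight $0$ on a complement. If $Gt$ is closed, Lemma 8 gives
$$F_t\cong F'_t\oplus(F_t/F_t')^{\vee\vee}.$$
If the second summand were nonzero, the socle of the right side would have rank greater than $\operatorname{rk}F'$. Hence $F'=F$.

It follows that a direct sum of stable bundles of slope $\mu$, of total rank $r$, injects into $F_t$. The determinant of this injection vanishes on an effective divisor of degree zero, so it vanishes nowhere. Thus $F_t$ is polystable.

By (T1), $\gamma(\mathcal E_{\tilde t})$ depends only on the orbit $Gt$. By (F3), some $\lambda(s)t$ tends to the closed orbit in the same fibre of $\kappa$. Then $\lambda(s)a(t)\lambda(s)^{-1}$ converges, so $a(t)$ preserves the $F^{\ge k}$. By Lemma 8, $\gamma$ is constant on the fibres of $\widetilde T\to Y$.

On a closed orbit the value of $\gamma$ is $(F_t,Z_t)$. If two closed orbits give the same value, then by (T1) they carry isomorphic sheaves. They coincide by Proposition 6(b). ∎

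## 8. Proof of Theorems A and B

Write $0$ also for $\kappa(0)\in Y$.

*Step 1: $\bar\gamma$ is continuous at $0$.* Let $y_\nu\to0$ in $Y$. By (F3), we can represent the $y_\nu$ by points $t_\nu\to0$ with closed orbits. Then $\bar\gamma(y_\nu)=(F_{t_\nu},Z_{t_\nu})$.

By (5), any subsequential limit in the compact space $\mathcal M$ is a weak limit of the corresponding $\mathcal E_{\tilde t_\nu}$. It equals $(F,Z)$ by (T3) and Lemma 5.

*Step 2: $\bar\gamma$ sends neighbourhoods of $0$ to neighbourhoods of $(F,Z)$.* Let $(F_\nu,Z_\nu)\to(F,Z)$. Choose finite-colength subsheaves $E_\nu\subset F_\nu$ with cycles $Z_\nu$.

By (5) and Lemma 4, they give solutions of $\Psi=0$ tending to the origin. Hence, for large $\nu$, we have $E_\nu\cong\mathcal E_{\tilde t_\nu}$ with $t_\nu\to0$. Thus $(F_\nu,Z_\nu)=\bar\gamma(\kappa(t_\nu))$. Since $\mathcal M$ is metrisable, the claim follows.

*Step 3: every semistable $E$ with $\gamma(E)\in\bar\gamma(Y)$ occurs in $\mathcal E$.* Write $\gamma(E)=(F_t,Z_t)$ with $Gt$ closed. By (T1), $\operatorname{gr}E$ occurs over $t$. Apply Proposition 6(a) to the Rees family that degenerates $E$ to $\operatorname{gr}E$.

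*Step 4: the topology.* Let $E$ be any family with $E_s$ semistable. Take the chart centred at $\gamma(E_s)$. By Step 3 and Proposition 6(a), near $s$ the family is pulled back from $\widetilde T$. By injectivity of $\bar\gamma$, the point $s$ maps to $0\in Y$.

By Proposition 7, the nearby fibres are semistable. By Step 1, $\gamma$ is continuous at $s$. So $\gamma$ is continuous on every semistable family, and consequently $\mathcal O_{\mathcal M}$ is a sheaf.

Apply this to $\mathcal E$ itself. The map $\widetilde T\to Y$ is a topological quotient map, by properness of $\pi$ and (F3). Hence $\bar\gamma$ is continuous. It is injective, $Y$ is locally compact, and $\mathcal M$ is Hausdorff. By Step 2, $\bar\gamma$ restricts to a homeomorphism from an open neighbourhood of $0$ onto an open neighbourhood $U$ of $(F,Z)$.

*Step 5: the structure sheaf.* Put
$$\mathcal B=(\kappa_*\pi_*\mathcal O_{\widetilde T})^G .$$
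By Grauert's direct image theorem and (F3), this is a coherent sheaf of algebras on $\kappa(\Omega)$. Its support is $Y$.

An invariant function takes a single value on each fibre of $\widetilde T\to Y$. Indeed, the fibres of $\pi$ are compact and connected, and all orbit closures in a fibre of $\kappa$ meet. So the stalks of $\mathcal B$ along $Y$ are local rings. The finite map $\operatorname{Specan}\mathcal B\to\kappa(\Omega)$ is therefore a homeomorphism onto $Y$. Hence $(Y,\mathcal B)$ is a complex space.

Evaluation on $\mathcal E$ gives a homomorphism $\mathcal O_{\mathcal M}\to\mathcal B$ over $U$. We construct its inverse.

Let $f$ be a section of $\mathcal B$ over an open subset $U'\subset U$, and let $E$ be a semistable family mapping into $U'$. By Step 3 and Proposition 6(a), $E$ is locally pulled back from $\widetilde T$. By Proposition 6(b) and invariance, the local pull-backs of $f$ are independent of the choices. They glue to a function $f_E$, compatibly with isomorphisms and base change.

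So $\mathcal O_{\mathcal M}\cong\mathcal B$ over $U$. This shows that $\mathcal M$ is a complex space and proves Theorem B. Assertion (1) of Theorem A follows from Step 4 and the definition of $\mathcal O_{\mathcal M}$.

*Step 6: assertion (2).* Suppose $F$ is stable and $Z=0$. Then $G=\mathbb C^*$ acts trivially, and $\widetilde T=T=(Y,\mathcal B)$. By Proposition 6, this is the base of a universal deformation of $F$. So the structure on $M^s$ is the usual one.

In any chart, the complement of $M^{ps}$ is the image of the locus in $\widetilde T$ where $\mathcal E_{\tilde t}$ is not locally free. The complement of $M^s$ is the image of the locus where $\mathcal E_{\tilde t}$ is either not locally free or not simple. Both loci are invariant analytic subsets. Their images are analytic by Remmert's theorem and (F3).

*Step 7: assertion (3).* The determinant line bundle of a family defines a holomorphic map $S\to\operatorname{Pic}X$, compatibly with base change. For a semistable family, this map agrees on points with $\det\circ\gamma$. Hence $\det$ is continuous on $\mathcal M$ by Step 4, and holomorphic by the definition of $\mathcal O_{\mathcal M}$.

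Its fibre $\mathcal M_{\mathcal D}$ is a compact complex space. It contains $M^s_{\mathcal D}$ and $M^{ps}_{\mathcal D}$ as Zariski open subspaces.

Finally, let $O$ be a Zariski open subset of a complex space. The sections of the structure sheaf that vanish on $O$ form a coherent ideal. This ideal makes $\overline O$ a complex space and does not change the structure on $O$. Taking $O=M^s_{\mathcal D}$ or $O=M^{ps}_{\mathcal D}$ completes the proof. ∎

## 9. Proof of Theorem C

Let $\omega$ be a Gauduchon metric. By the Kobayashi–Hitchin correspondence [Bu, LT], $\mathcal M_{\mathcal D}$ is the space of ideal projectively anti-self-dual connections with fixed determinant. Fact (F1) holds for $\mathcal M_{\mathcal D}$, and (F2) remains true.

Sections 3–6 make no other use of the Kähler condition. In Lemma 5 the two slopes agree because both determinants are $\mathcal D$.

Fix $(F,Z)$ with $F$ stable. Then $G=\mathbb C^*$ acts trivially on the chart. Replace $\widetilde T$ by the fibre of $\det:\widetilde T\to\operatorname{Pic}X$ over $\mathcal D$. As a set, this is a union of fibres of $\pi$. Let $Y$ be its image in $T$.

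We claim that $F_t$ is stable for $t\in Y$ near $0$. Otherwise there are $t_\nu\to0$ and saturated stable subsheaves $E'_\nu\subset F_{t_\nu}$ of maximal slope and of some rank $k<r$. Steps 1 and 2 of Proposition 7 apply unchanged to a Gauduchon metric. So we may assume that the $E'_\nu$ have fixed Chern classes and bounded degrees.

On each component of $\operatorname{Pic}X$ the degree is a proper function. This is because it is a homomorphism whose kernel on $\operatorname{Pic}^0X$ is the compact group of unitary flat bundles [LT, §1.3]. Passing to a subsequence, we can therefore write $\det E'_\nu=\mathcal D'\otimes L_\nu^{k}$ with $\mathcal D'$ fixed and $L_\nu\to\mathcal O_X$.

Apply (F1) and (5) to $E'_\nu\otimes L_\nu^{-1}$. Twisting by $L_\nu$ does not affect weak convergence. So a further subsequence satisfies $E'_\nu\rightharpoonup(F'',Z'')$, where $F''$ is polystable of rank $k$ and $\mu(F'')\ge\mu(F)$.

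Since $F$ is stable, $\operatorname{Hom}(F'',F)=0$. Apply (T3) and Lemmas 4 and 3(b) with the finite set $\operatorname{supp}(Z+Z'')$. They force the inclusions $E'_\nu\to F_{t_\nu}$ to vanish for large $\nu$. This contradiction proves the claim.

After shrinking $\mathbb B$, the map $t\mapsto(F_t,Z_t)$ sends $Y$ to $\mathcal M_{\mathcal D}$. It is injective by (T1) and Proposition 6(b). Steps 1–5 of §8 now apply with trivial group action, using families of stable sheaves whose map to $\operatorname{Pic}X$ is the constant $\mathcal D$.

They show that a neighbourhood of $(F,Z)$ consists of pairs with stable bundle, and that it is isomorphic to an open subset of the complex space $(Y,\pi_*\mathcal O_{\widetilde T})$. For $Z=0$ this is the universal deformation of $F$ with fixed determinant. ∎
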